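\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{conjecture}{Conjecture}
\numberwithin{equation}{section}
\def\sumflat{\sideset{}{^\flat}\sum}
\def\sumstar{\sideset{}{^*}\sum}
\def\sumprime{\sideset{}{'}\sum}
\def\ba{\boldsymbol{\alpha}}
\def\bb{\boldsymbol{\beta}}
\def\fa{\mathfrak a}
\def\fS{\mathfrak S}
\def\cB{\mathcal B}
\def\cC{\mathcal C}
\def\cD{\mathcal D}
\def\cE{\mathcal E}
\def\cG{\mathcal G}
\def\cJ{\mathcal J}
\def\cL{\mathcal L}
\def\cM{\mathcal M}
\def\cP{\mathcal P}
\def\cR{\mathcal R}
\def\cX{\mathcal X}
\def\cZ{\mathcal Z}
\def\lle{\preccurlyeq}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\Kl}{Kl}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\sgn}{sgn}
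\begin{document}

\title[The sixth moment for almost all moduli]{The sixth moment of Dirichlet $L$-functions for almost all moduli}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

\noindent Asymptotic formulae for moments of $L$-functions have been conjectured in great generality and proved in few cases. Keating and Snaith \cite{KS} predicted the leading terms from random matrix theory, and Conrey, Farmer, Keating, Rubinstein and Snaith \cite{CFKRS} gave a recipe for the lower order terms. For the Dirichlet $L$-functions of a single modulus, the even moments that can be evaluated end with the fourth (see Young \cite{Y1}).

Let $\chi \bmod q$ be primitive, with $\chi(-1)=(-1)^\fa$ and $\fa\in\{0,1\}$, and put
$$
\Lambda(\tfrac12+s,\chi)=\Big(\frac q\pi\Big)^{s/2}\Gamma\Big(\frac14+\frac{\fa+s}2\Big)L(\tfrac12+s,\chi).
$$
We write $\sum^*$ and $\sum^\flat$ for sums over primitive and over even primitive characters, and $\phi^*(q)$ and $\phi^\flat(q)$ for the numbers of such characters. The leading term predicted for the sixth moment is as follows.

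\begin{conjecture}
As $q\to\infty$ with $q\not\equiv2\pmod 4$,
$$
\sumflat_{\chi\bmod q}|L(\tfrac12,\chi)|^6\sim42\,a_3(q)\,\phi^\flat(q)\frac{(\log q)^9}{9!},
$$
where $a_3(q)=\prod_{p\mid q}(1-\frac1p)^9\prod_{p\nmid q}(1-\frac1p)^4(1+\frac4p+\frac1{p^2})$.
\end{conjecture}

Progress on this conjecture has relied on summing over $q\le Q$. Huxley \cite{Hux} obtained an upper bound of the right order for that sum. Conrey, Iwaniec and Soundararajan \cite{CIS} introduced a short integration along the critical line and proved the full asymptotic formula, with an error $O(Q^{19/10+\epsilon})$. Chandee, Li, Matom\"aki and Radziwi\l\l\ \cite{CLMR6} removed the integration, with an error $O(Q^{2-11/1196+\epsilon})$. The leading term of the integrated eighth moment is found in \cite{CL} and \cite{CLMR8}.

In this paper we keep the short integration and remove the sum over $q$, apart from a thin set of exceptional moduli. We state two corollaries here, and the theorems in the next section. All the results are unconditional.

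\begin{corollary}\label{cor1}
There are a constant $\eta>0$ and a set of integers, with $O(Q^{1-\eta})$ elements up to $Q$, such that
$$
\sumflat_{\chi\bmod q}\int_{-\infty}^\infty|\Lambda(\tfrac12+it,\chi)|^6dt\sim42\,a_3(q)\,\phi^\flat(q)\frac{(\log q)^9}{9!}\int_{-\infty}^\infty\Big|\Gamma\Big(\frac14+\frac{it}2\Big)\Big|^6dt
$$
as $q\not\equiv2\pmod4$ tends to infinity outside this set. In particular the formula holds for almost all primes $q$.
\end{corollary}

From a twisted form of this result we deduce the true size of the error term in the theorem of \cite{CIS}. Let $E(q)$ be the left side above minus the complete main term of \cite{CFKRS}; see \eqref{Edef}. Let $\Psi$ be a fixed smooth function supported in $[1,2]$, with Mellin transform $\widetilde\Psi$.

\begin{corollary}\label{cor2}
For some $\eta>0$ we have
$$
\sum_q\Psi\Big(\frac qQ\Big)E(q)=\cC\,\widetilde\Psi(\tfrac32)\,Q^{3/2}+O(Q^{3/2-\eta}),
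$$
where
$$
\cC=\frac J2\,\zeta(\tfrac12)^{10}\prod_p\Big(1-\frac1{\sqrt p}\Big)^{10}\Big(1-\frac1p\Big)I\Big(\frac1{\sqrt p}\Big)>0.
$$
The rational function $I$ and the integral $J$ are given in \eqref{Ix} and \eqref{Jdef}.
\end{corollary}

Thus the exponent $19/10$ may be replaced by $3/2$, and by nothing smaller. The term of size $Q^{3/2}$ is not produced by the recipe. It is an analogue of the term $X^{3/4}$ in the cubic moment of quadratic $L$-functions, predicted by Diaconu, Goldfeld and Hoffstein \cite{DGH} and established by Diaconu and Whitehead \cite{DW}.

The sixth moment for an individual modulus leads to the sums $\sum_{n\le N}d_3(n)d_3(n+l)$ with $N=q^{3/2}$ and $q\mid l$. We need to evaluate these with an error $N^{2/3-c}$ on average over $l$. The exponential sum $\sum_{n\le N}d_3(n)e(n\theta)$ is $O(N^{2/3+\epsilon})$ on the minor arcs, and this just fails to suffice. Our main step is to show that the $\theta$ at which this bound is nearly attained carry little of the mean square. We prove such a large values estimate near fractions whose denominators have a prime factor of a prescribed size. We then use Young's large sieve for rationals \cite{Y2} to show that very few $\theta$ lack such approximations.

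Several of the ingredients have precedents. Factorable denominators were used by Munshi \cite{Mun} in Jutila's circle method. Duality and Poisson summation are applied to the Kloosterman sums of the $GL(3)$ Voronoi formula by Dasgupta, Leung and Young \cite{DLY}. The passage from additive divisor sums to the terms of the recipe follows Conrey and Keating \cite{CK}; see also \cite{BT}. For Corollary \ref{cor2} we regard the divisor switch of \cite{CIS} as a functional equation, as is suggested in \cite{Y2}, and apply it to a double Dirichlet series in the spirit of \cite{DGH}.

The constant $\eta$ is effective but small, and we do not compute it. We have not been able to remove either the exceptional set or the integration over $t$.

\section{Shifted moments and the main theorems}

\noindent Let $A=(\ba,\bb)=(\alpha_1,\alpha_2,\alpha_3,\beta_1,\beta_2,\beta_3)$, and write also $\beta_j=\alpha_{3+j}$. Put
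$$
A_{s,t}=(\ba+s+it,\ \bb-s+it),\qquad A_s=A_{s,0},\qquad A^*=(\bb,\ba),\qquad\delta(A)=\frac12\sum_{j=1}^3(\alpha_j-\beta_j),
$$
and $\sigma(n;\ba)=\sum_{n_1n_2n_3=n}n_1^{-\alpha_1}n_2^{-\alpha_2}n_3^{-\alpha_3}$. Define
\begin{gather*}
\cL(\chi;A)=\prod_{j=1}^3L(\tfrac12+\alpha_j,\chi)L(\tfrac12-\beta_j,\overline\chi),\\
G_\fa(A)=\prod_{j=1}^3\Gamma\Big(\frac14+\frac{\fa+\alpha_j}2\Big)\Gamma\Big(\frac14+\frac{\fa-\beta_j}2\Big).
\end{gather*}
By the functional equation, $\Lambda(\chi;A)=(q/\pi)^{\delta(A)}G_\fa(A)\cL(\chi;A)$ is unchanged by every permutation $\varpi$ of the six shifts. Equivalently,
\begin{equation}\label{FE}
\cL(\chi;A)=\cX_\varpi(q;A)\cL(\chi;\varpi A),\qquad\cX_\varpi(q;A)=\Big(\frac q\pi\Big)^{\delta(\varpi A)-\delta(A)}\frac{G_\fa(\varpi A)}{G_\fa(A)}.
\end{equation}
Sums over $\varpi$ run over the twenty cosets in $S_6/(S_3\times S_3)$. We call $\varpi$ a $j$-swap if it exchanges $j$ of the $\alpha$'s with $j$ of the $\beta$'s.

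Let $\langle F\rangle$ be the mean of $F(X)$ over the circle $|X|=1$. Put
$$
\cL_p(X;A)=\prod_{j=1}^3\Big(1-\frac X{p^{1/2+\alpha_j}}\Big)^{-1}\Big(1-\frac{X^{-1}}{p^{1/2-\beta_j}}\Big)^{-1},\qquad\cZ(A)=\prod_{i,j=1}^3\zeta(1+\alpha_i-\beta_j),
$$
and let $\zeta_p$ and $\cZ_p$ denote the Euler factors of $\zeta$ and $\cZ$. For a positive rational $r$ coprime to $q$ put
$$
\cB(q,r;A)=\cZ(A)\prod_{p\mid q}\cZ_p(A)^{-1}\prod_{p\nmid q}\cZ_p(A)^{-1}\big\langle X^{v_p(r)}\cL_p(X;A)\big\rangle.
$$
When all $|\Re\alpha_j|\le1/5$ the product converges absolutely, and $\cB\ll q^\epsilon|\cZ|$ uniformly in $r$. The function
$$
\widetilde{\mathcal Q}(q;A)=\sum_\varpi\Big(\frac q\pi\Big)^{\delta(\varpi A)}G_0(\varpi A)\,\cB(q,1;\varpi A)
$$
is holomorphic in this region (see \cite{CFKRS}).

\begin{conjecture}[\cite{CFKRS}]
For small shifts, $\sum^\flat_{\chi\bmod q}\Lambda(\chi;A)=\phi^\flat(q)\widetilde{\mathcal Q}(q;A)+O(q^{1/2+\epsilon})$.
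\end{conjecture}

For $q>1$ we study the integrated error
\begin{equation}\label{Edef}
E(q;A)=\int_{-\infty}^\infty\Big(\sumflat_{\chi\bmod q}\Lambda(\chi;A_{0,t})-\phi^\flat(q)\widetilde{\mathcal Q}(q;A_{0,t})\Big)dt,\qquad E(q)=E(q;0).
\end{equation}
The main theorem of \cite{CIS} states that $\sum_q\Psi(q/Q)E(q;A)\ll Q^{19/10+\epsilon}$ for shifts $\ll1/\log Q$. We prove the following two theorems, in which $\eta>0$ is an absolute constant.

\begin{theorem}\label{thm1}
Uniformly for $|\alpha_j|,|\beta_j|\le\eta$ we have
$$
\sum_{1<q\le Q}|E(q;A)|\ll Q^{2-\eta}.
$$
\end{theorem}

\begin{theorem}\label{thm2}
Uniformly for $|\alpha_j|,|\beta_j|\le\eta$ we have
$$
\sum_q\Psi\Big(\frac qQ\Big)E(q;A)=\cC(A)\widetilde\Psi(\tfrac32)Q^{3/2}+O(Q^{3/2-\eta}),
$$
where $\cC(A)$ is the holomorphic function given in \eqref{CA}.
\end{theorem}

By Theorem \ref{thm1}, $|E(q)|\le q^{1-\eta/2}$ for all but $O(Q^{1-\eta/2})$ moduli $q\le Q$. Corollary \ref{cor1} follows from this and the evaluation of the leading term of $\widetilde{\mathcal Q}$ in \cite{CFKRS}.

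Both theorems rest on a twisted formula. Call $A$ \emph{$(\epsilon,T)$-admissible} if $|\Re\alpha_j|\le\epsilon$, $|\Im\alpha_j|\le T$ and $|\alpha_i-\alpha_j|\ge1/T$ for all distinct $i,j\le6$.

\begin{theorem}\label{thm3}
There are absolute constants $\eta_1>0$ and $C_1$ with the following property. Let $T\ge2$ and $\fa\in\{0,1\}$, let $A$ be $(\eta_1,T)$-admissible, and let $r=h/k>0$ be in lowest terms with $hk\le T$. Let $\varphi$ be holomorphic in $|\Im t|\le1/4$, with $|\varphi(t)|\le e^{-|t|/T}$ there. Then
\begin{multline*}
\sum_{\substack{1<q\le Q\\(q,hk)=1}}\bigg|\int_{-\infty}^\infty\varphi(t)\bigg(\sumstar_{\substack{\chi\bmod q\\\chi(-1)=(-1)^\fa}}\chi(r)r^{-it}\cL(\chi;A_{0,t})\\
-\frac{\phi^*(q)}2\sum_\varpi\cX_\varpi(q;A_{0,t})\cB(q,r;\varpi A)\bigg)dt\bigg|\ll T^{C_1}Q^{2-\eta_1}.
\end{multline*}
\end{theorem}

Theorems \ref{thm3} and \ref{thm1} are proved in \S\S3--8, and Theorem \ref{thm2} in \S\S9--11. In each argument $\epsilon$ is a small positive constant which is fixed last. The constants implied by $O(\epsilon)$ are absolute, and other implied constants may depend on $\epsilon$.

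\section{Preliminary estimates}

\noindent We quote two large sieve bounds. The first is the standard consequence of the hybrid large sieve and the approximate functional equation (see \cite{Hux} and \cite[\S8]{CIS}).

\begin{lemma}\label{sixth}
For $R,T\ge1$ and $\sigma\ge\frac12-\epsilon$ we have
$$
\sum_{q\le R}\ \sumstar_{\chi\bmod q}\int_{-T}^T|L(\sigma+it,\chi)|^6dt\ll(RT)^{O(\epsilon)}\big(R^2T+(RT)^{3/2}\big),
$$
where $q=1$ is omitted if $\sigma>3/4$.
\end{lemma}

The second is the dual form of \cite[Corollary 1.4]{Y2}.

\begin{lemma}[Young]\label{young}
For $B,D\ge1$ and any complex numbers $c_\chi$,
$$
\sum_{\substack{a,b\le B\\(a,b)=1}}\Big|\sum_{d\le D}\ \sumstar_{\chi\bmod d}c_\chi\chi(a)\overline\chi(b)\Big|^2\ll(B^2+D^2)^{1+\epsilon}\sum_\chi|c_\chi|^2.
$$
\end{lemma}

For the rest of this section $N$ is large, $A$ is $(\epsilon,N^\epsilon)$-admissible, and $X\lle Y$ means $X\ll N^{O(\epsilon)}Y$.

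If $\chi\bmod q$ is induced by the primitive character $\chi^*\bmod q^*$, then M\"obius inversion gives
$$
\tau(\chi,m):=\sum_{b\bmod q}\chi(b)e\Big(\frac{bm}q\Big)=\tau(\chi^*,1)\sum_{d\mid(m,q/q^*)}d\,\overline{\chi^*}\Big(\frac md\Big)(\mu\chi^*)\Big(\frac q{dq^*}\Big).
$$
It follows that, for $\Re s\ge1/2$,
\begin{gather}
|\tau(\chi,m)|^2\ll q^{1+\epsilon}(m,q),\label{gauss}\\
D(s,\chi;\ba):=\sum_m\frac{\sigma(m;\ba)\tau(\overline\chi,m)}{m^s}\ll q^{1/2+O(\epsilon)}\prod_{j=1}^3|L(s+\alpha_j,\chi^*)|,\label{Dbound}
\end{gather}
the series being continued analytically. If $\chi$ is principal and $\Re s\ge1-\epsilon$, the factor $q^{1/2}$ may be omitted from \eqref{Dbound}. For $(b,f)=1$ we have
\begin{equation}\label{addtwist}
\sum_m\frac{\sigma(m;\ba)e(bm/f)}{m^s}=\frac1{\phi(f)}\sum_{\chi\bmod f}\chi(b)D(s,\chi;\ba).
\end{equation}
Let $\rho_i(b/f)$ be the residue of \eqref{addtwist} at $s=1-\alpha_i$. Only the principal character contributes to it. So it depends only on $f$, and $\rho_i(b/f)\lle f^{-1+O(\epsilon)}$. Comparing Euler products, we find that
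\begin{equation}\label{rho}
\rho_i(\xi)=c_i\int_{\widehat{\mathbb Z}}e(\xi x)\prod_pd\nu_{i,p}(x_p),\qquad c_i=\prod_{i'\ne i}\zeta(1+\alpha_{i'}-\alpha_i).
\end{equation}
Here $i'\le3$, and $\nu_{i,p}$ is the complex measure of total mass $1$ on $\mathbb Z_p$ with density
$$
c_{i,p}^{-1}\,\sigma(p^{v_p(x)};\ba-\alpha_i),
$$
where $c_{i,p}$ is the Euler factor of $c_i$. We write $\rho_j'$, $c_j'$, $\nu'_{j,p}$ for the same objects formed with $-\bb$ in place of $\ba$.

Let $w$ be smooth and supported in $[N^{1-\epsilon},N]$, with $w^{(j)}\ll_jN^{(\epsilon-1)j}$. Put
$$
S(\theta)=\sum_m\sigma(m;\ba)w(m)e(m\theta),\qquad S^\sharp(\xi,\lambda)=\sum_{i=1}^3\rho_i(\xi)\int w(x)x^{-\alpha_i}e(\lambda x)\,dx.
$$
The lattice $\Gamma_\theta=\{(f,N(f\theta-b)):f,b\in\mathbb Z\}$ has covolume $N$. Let $\hgt(\theta)\le N^{1/2}$ be the length, in the maximum norm, of its shortest non-zero vector.

\begin{lemma}\label{sup}
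We have $S(\theta)\lle N^{2/3}+N/\hgt(\theta)$.
\end{lemma}

\begin{proof}
Write $m=m_1m_2m_3$ and localize each variable smoothly to $m_i\asymp X_i$. By symmetry we may suppose that $X_1\gg N^{1/3-\epsilon}$. By Poisson summation in $m_1$, this part of $S(\theta)$ is
$$
\lle1+X_1\,\#\{1\le n\le L:\|n\theta\|\le L/N\},\qquad L=N^{1+O(\epsilon)}/X_1.
$$
The number of non-zero points of $\Gamma_\theta$ in $[-L,L]^2$ is $\ll L/\hgt(\theta)+L^2/N$, and the Lemma follows.
\end{proof}

\begin{lemma}\label{major}
For $1\le H\le N$,
$$
\sum_{f\le H}\ \sumstar_{b\bmod f}\int_{|\lambda|\le H/(fN)}\Big|S\Big(\frac bf+\lambda\Big)-S^\sharp\Big(\frac bf,\lambda\Big)\Big|^2d\lambda\lle H^2.
$$
\end{lemma}

\begin{proof}
Let $D_{b/f}(s)$ be the function in \eqref{addtwist}. By Mellin inversion, $S-S^\sharp$ equals
$$
\int w(x)e(\lambda x)x^{-1/2}\,\frac1{2\pi}\int_{|t|\le N^{2\epsilon}H/f}D_{b/f}(\tfrac12+it)x^{it}\,dt\,dx
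$$
up to a negligible error. We apply Plancherel's theorem in $\lambda$ and then in $x$, and sum over $b$ using orthogonality and \eqref{Dbound}. This bounds our sum by
$$
N^{O(\epsilon)}\sum_{f\le H}\sum_{\chi\bmod f}\int_{|t|\le N^{2\epsilon}H/f}\prod_{j=1}^3|L(\tfrac12+\alpha_j+it,\chi^*)|^2dt.
$$
By Lemma \ref{sixth} the terms with $f\asymp R$ contribute $\lle RH+H^{3/2}$.
\end{proof}

\section{Large values on the minor arcs}

\noindent Lemma \ref{sup} and Parseval's identity bound the fourth moment of $S$ on the minor arcs by $N^{7/3+O(\epsilon)}$. In this section we save a power of $N$.

\begin{proposition}\label{minor}
There is an absolute constant $\kappa>0$ such that, if $\epsilon\le\kappa$, then
$$
\int_{\substack{0\le\theta\le1\\\hgt(\theta)>N^{1/2-\kappa}}}|S(\theta)|^4d\theta\ll N^{7/3-\kappa}.
$$
\end{proposition}

The hypotheses on $A$ and $w$ become weaker as $\epsilon$ increases, so we may take $\epsilon=\kappa$. Let $\nu$ be a large absolute integer, let $\epsilon$ be small in terms of $\nu$, and put
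$$
P=N^{1/(2\nu)},\qquad Y=P^{2/5}.
$$
Call a reduced fraction $b/q$ \emph{convenient} if $N^{1/2-2\epsilon}Y\le q\le N^{1/2+2\epsilon}Y$ and $q$ has a prime factor in $(P,2P]$.

\begin{lemma}\label{cover}
Apart from a set of measure $\lle N^{-2/5}$, every $\theta\in[0,1]$ with $\hgt(\theta)>N^{1/2-\epsilon}$ lies within $N^{3\epsilon-1}$ of $\gg Y^2/\log N$ convenient fractions.
\end{lemma}

\begin{proof}
The lattice $\Gamma_\theta$ has a basis $(q_i,N(q_i\theta-b_i))$, $i=1,2$, of vectors of length $\ll N^{1/2+\epsilon}$, with $q_1\ge q_2\ge0$. Since $q_1b_2-q_2b_1=\pm1$, we have $(q_1,q_2)=1$ and $q_1\gg N^{1/2-\epsilon}$, and hence $q_2\ge1$. The pair $(q_1,q_2)$ determines $b_1\bmod q_1$ up to sign. So each pair arises from a set of $\theta$ of measure $\lle1/N$.

For coprime $i,j\in(Y,2Y]$, the fractions $(ib_1+jb_2)/(iq_1+jq_2)$ are reduced and distinct. They lie within $N^{3\epsilon-1}$ of $\theta$, and their denominators have the required size. For a prime $p\in(P,2P]$ let $\Omega_p$ be the set of the residues $-j\overline i\bmod p$. These are non-zero and distinct, because $4Y^2<P$. Thus
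$$
\mu:=\sum_{P<p\le2P}\frac{|\Omega_p|}{p-1}\asymp\frac{Y^2}{\log N}.
$$
If $q_1\overline{q_2}\in\Omega_p$, then $p$ divides one of the denominators. Each denominator has $O(1)$ prime factors exceeding $P$. Call $(q_1,q_2)$ \emph{bad} if $q_1\overline{q_2}\in\Omega_p$ for fewer than $\mu/2$ of the primes $p\nmid q_1q_2$. It suffices to show that there are $\lle N^{3/5}$ bad pairs.

Put $F_p=1_{\Omega_p}(q_1\overline{q_2})-|\Omega_p|/(p-1)$ if $p\nmid q_1q_2$, and $F_p=0$ otherwise. Then $F_p=\sum c_\chi\chi(q_1)\overline\chi(q_2)$, summed over the primitive characters modulo $p$, and $\sum|c_\chi|^2\le|\Omega_p|/(p-1)$. Hence
$$
F=\sum_{P<p_1<\dots<p_\nu\le2P}F_{p_1}\cdots F_{p_\nu}
$$
is a combination of primitive characters with moduli $\ll N^{1/2}$, whose coefficients have square sum at most $\mu^\nu$. Lemma \ref{young} gives $\sum_{q_1,q_2}|F|^2\lle N\mu^\nu$.

For a bad pair we have $\sum_pF_p\le-\mu/2+O(1)$, and $\sum_p|F_p|^j\le2\mu$ for every $j\ge1$. By Newton's identities, $\nu!F=(\sum_pF_p)^\nu+O(\mu^{\nu-1})$, so that $|F|\gg\mu^\nu$. The number of bad pairs is therefore $\lle N\mu^{-\nu}\lle NY^{-2\nu}=N^{3/5}$.
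\end{proof}

\begin{lemma}\label{large}
Let $|\lambda|\le N^{3\epsilon-1}$, and let $\cR$ be a set of convenient fractions which are distinct modulo $1$. Then, with $C$ an absolute constant independent of $\nu$,
$$
\sum_{b/q\in\cR}\Big|S\Big(\frac bq+\lambda\Big)\Big|^2\lle\frac{N^2Y^4}P+|\cR|N^{5/4}P^C.
$$
\end{lemma}

\begin{proof}
Localize $m_i\asymp X_i$ as before, and absorb $e(\lambda m_1m_2m_3)$ and the shifts into the weight. We obtain sums $\sum U(\mathbf m)e(bm_1m_2m_3/q)$, in which $U\lle1$ and each derivative $m_i\partial/\partial m_i$ costs $N^{O(\epsilon)}$. By Poisson summation such a sum is
$$
\frac1{q^3}\sum_{\mathbf n\in\mathbb Z^3}\widehat U\Big(\frac{\mathbf n}q\Big)T(\mathbf n),\qquad T(\mathbf n)=\sum_{\mathbf x\bmod q}e\Big(\frac{bx_1x_2x_3+\mathbf n\cdot\mathbf x}q\Big).
$$
Suppose that one, two or three specified frequencies vanish, and undo the Poisson summation in the others. Up to relabelling, the contributions are respectively
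$$
\lle X_3\sum_{q\mid m_1m_2}1,\qquad\lle X_2X_3\sum_{m_1}\frac{(m_1,q)}q,\qquad\lle N\sum_{x\bmod q}\frac{(x,q)}{q^2},
$$
with $m_i\asymp X_i$. Each of these is $\lle N/q$, which is acceptable. By inclusion and exclusion we may therefore suppose that $n_1n_2n_3\ne0$. By the decay of $\widehat U$ we may also suppose that $|n_1n_2n_3|\le M=N^{1/2+O(\epsilon)}Y^3$.

Write $\Kl(m,n;c)=\sum^*_{x\bmod c}e((m\overline x+nx)/c)$. Summing over $x_3$ and sorting by $d=(x_1,q)$ gives
$$
T(\mathbf n)=q\sum_{d\mid(q,n_2,n_3)}d\,\Kl(n_1,-\overline bn_2n_3/d^2;q/d).
$$
We apply Selberg's identity $\Kl(m,n;c)=\sum_{g\mid(m,n,c)}g\Kl(1,mn/g^2;c/g)$, and put $f=dg$ and $n=-n_1n_2n_3/f^2$. The non-zero frequencies then contribute
\begin{equation}\label{voronoi}
\sum_{f\mid q}\frac{Nf}{q^2}\sum_{0<|n|\le M/f^2}a_f(n;q)\Kl(\overline b,n;q/f).
\end{equation}
The coefficient $a_f(n;u)$ is independent of $b$, and depends on $u$ only through $\widehat U(\mathbf n/u)$. Both $a_f$ and $u\,\partial a_f/\partial u$ are $\lle1$. We write $a_f(n;q)$ as its value at the lower end of the range of $q$ plus the integral of its derivative. By Minkowski's inequality, and since $\cR$ is arbitrary, we may then suppose that $a_f(n)\lle1$ is independent of $q$. Let $S_f(b/q)$ be the term of \eqref{voronoi} belonging to $f$. By Cauchy's inequality it suffices to bound $\sum_{\cR}\sum_{f\mid q}|S_f(b/q)|^2$.

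Put $c=q/f$ and $M'=M/f^2$. Orthogonality gives
\begin{equation}\label{onemod}
\sumstar_{b\bmod q}\Big|\sum_{|n|\le M'}a(n)\Kl(\overline b,n;c)\Big|^2\ll fc(c+M')\sum_n|a(n)|^2,
\end{equation}
and so $\sum^*_b|S_f(b/q)|^2\lle N^{3/2}Y^3/f$. Hence the terms with $f>P$ contribute $\lle N^2Y^4/P$. So do the moduli whose square-full part exceeds $P^2$, since there are $\lle N^{1/2}Y/P$ of them.

For each remaining $q$ choose a prime factor $p\in(P,2P]$. As $f\le P$, we have $q=fc_0p$ with $c_0$ an integer. There are $\lle N^{1/2}Y/P$ pairs $(f,c_0)$. It therefore suffices to prove, for the set $\cR'$ of fractions belonging to one pair, that
\begin{equation}\label{halasz}
\sum_{b/q\in\cR'}|S_f(b/q)|^2\lle N^{3/2}Y^3+|\cR'|N^{5/4}P^C.
\end{equation}
The first term here is no larger than our bound for a single modulus, and this is the source of the saving.

We use the method of Hal\'asz and Montgomery. Let $V\ge1_{[-1,1]}$ be a Schwartz function with $\widehat V$ supported in $[-1,1]$. By duality we must bound the norm of the matrix, indexed by $\cR'$, with entries
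$$
\sum_nV\Big(\frac n{M'}\Big)\Kl(\overline{b_1},n;c_0p_1)\overline{\Kl(\overline{b_2},n;c_0p_2)}.
$$
By \eqref{onemod}, the part with $p_1=p_2$ has norm $\lle N^{1/2}YM/f$. This gives the first term in \eqref{halasz}. If $p_1\ne p_2$, put $L=c_0p_1p_2$. By Poisson summation the entry is
$$
\ll M'\sum_{|l|\le L/M'}\bigg|\sumstar_{\substack{x_i\bmod c_0p_i\\x_1p_2-x_2p_1\equiv l\bmod L}}e\Big(\frac{\overline{b_1x_1}}{c_0p_1}-\frac{\overline{b_2x_2}}{c_0p_2}\Big)\bigg|.
$$
Here $L/M'\le P^3$. The sum with $l=0$ is empty, because reduced fractions with different denominators are distinct modulo $1$. For $l\ne0$, let $c'$ be the product of the primes $\ell$ with $\ell\,\|\,c_0$ and $\ell\nmid lp_1p_2$. Then $c_0/c'\ll P^7$. By the Chinese remainder theorem, the inner sum is the product of a sum with $P^{O(1)}$ terms and, for each $\ell\mid c'$, a sum which after rescaling is
$$
\sum_{\substack{x_1,x_2\in\mathbb F_\ell^*\\x_1+x_2=1}}e\Big(\frac{a_1\overline{x_1}+a_2\overline{x_2}}\ell\Big)=e\Big(\frac{a_1+a_2}\ell\Big)\sum_{u\ne0,-1}e\Big(\frac{a_1u+a_2\overline u}\ell\Big),\qquad\ell\nmid a_1a_2.
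$$
By Weil's bound this is at most $3\sqrt\ell$ in absolute value. Thus each entry with $p_1\ne p_2$ is $\lle c_0^{3/2}P^{O(1)}\lle N^{3/4}P^{O(1)}$. Since $(Nf/q^2)^2\sum_n|a_f(n)|^2\lle N^{1/2}$, these entries give the second term in \eqref{halasz}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{minor}]
Fix $\nu$ so that $P^C\le N^{1/40}$. On the range of integration $S\lle N^{2/3}$, by Lemma \ref{sup}. The exceptional set of Lemma \ref{cover} therefore contributes $\lle N^{8/3-2/5}=N^{7/3-1/15}$. By Parseval's identity, the $\theta$ with $|S(\theta)|\le N^{13/20}$ contribute $\lle N^{7/3-1/30}$.

Let $\Omega$ be the set of the remaining $\theta$, and let $\cR_\lambda$ be the set of convenient fractions modulo $1$ with $|S(b/q+\lambda)|>N^{13/20}$. For $\cR=\cR_\lambda$ the last term in Lemma \ref{large} may be absorbed into the left side. Hence, by Lemma \ref{cover},
$$
Y^2\int_\Omega|S(\theta)|^2d\theta\lle\int_{|\lambda|\le N^{3\epsilon-1}}\sum_{b/q\in\cR_\lambda}\Big|S\Big(\frac bq+\lambda\Big)\Big|^2d\lambda\lle\frac{NY^4}P.
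$$
It follows that $\int_\Omega|S|^4\lle N^{7/3}P^{-1/5}$. We finish by taking $\epsilon=\kappa$ small enough.
\end{proof}

\section{The additive divisor problem on average}

\noindent Let $h,k,l$ be non-zero integers, let $F$ be a periodic function on $\mathbb Z^2$, and let $W$ be a smooth function on $(0,\infty)^2$. Put
$$
\cE(l;F,W)=\sum_{hm-kn=l}\sigma(m;\ba)\sigma(n;-\bb)F(m,n)W(m,n)-\sum_{i,j=1}^3\fS_{ij}(l;F)J_{ij}(l;W).
$$
Here $J_{ij}(\,\cdot\,;W)$ is the density of the image of $W(x,y)x^{-\alpha_i}y^{\beta_j}dx\,dy$ under the map $(x,y)\mapsto hx-ky$. The singular series is linear in $F$, and for $F(x,y)=e(\xi x+\xi'y)$ it is
\begin{equation}\label{sing}
\fS_{ij}(l;F)=\sum_{f\ge1}\ \sumstar_{b\bmod f}\rho_i\Big(\xi+\frac{hb}f\Big)\rho_j'\Big(\xi'-\frac{kb}f\Big)e\Big(-\frac{lb}f\Big).
\end{equation}

If $g$ has period $d\mid f$ and $|g|\le1$, then expanding $g$ in additive characters gives
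\begin{equation}\label{raman}
\Big|\sumstar_{b\bmod f}g(b)e\Big(\frac{lb}f\Big)\Big|\le\sum_{j\bmod d}\Big(l+\frac{jf}d,f\Big)\le d^2(l,f).
\end{equation}
If $d$ is a common denominator of $\xi$ and $\xi'$, then the product $\rho_i\rho_j'$ in \eqref{sing} depends only on $b$ modulo $(d,f)$. So the sum over $b$ is
\begin{equation}\label{singterm}
\lle|dhk|^{O(1)}(l,f)f^{-2+O(\epsilon)},
\end{equation}
and the sum over $f$ converges absolutely. If $F=\prod_pF_p$, with $F_p$ periodic modulo a power of $p$, then \eqref{rho} and Fourier inversion on $\mathbb Z_p$ give
\begin{equation}\label{singprod}
\fS_{ij}(l;F)=c_ic_j'\prod_p\fS_p(l),
\end{equation}
where $\fS_p$ is the continuous density of the image of $F_p\,d\nu_{i,p}\,d\nu'_{j,p}$ under $(x,y)\mapsto hx-ky$. In particular, if $F$ is multiplied by a periodic function $C(hx-ky)$, then $\fS_{ij}(l;F)$ and $\cE(l;F,W)$ are multiplied by $C(l)$.

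\begin{proposition}\label{additive}
There are absolute constants $\eta_0>0$ and $C_0$ with the following property. Let $N,K\ge2$, let $A$ be $(\eta_0,K)$-admissible, and let $|h|,|k|\le K$. Let $F=e(\xi x+\xi'y)$, where $\xi$ and $\xi'$ have a common denominator at most $K$. Let $W$ be supported in $[N/K,N]^2$, with derivatives of order $j\ge0$ bounded by $O_j((K/N)^j)$. Then
$$
\sum_{l\ne0}|\cE(l;F,W)|\ll K^{C_0}N^{5/3-\eta_0}.
$$
\end{proposition}

\begin{proof}
The dependence on $K$ is to be polynomial, so by a Fourier expansion we may suppose that $W(x,y)=w_1(x)w_2(y)$. We take $\eta_0=\epsilon$ much smaller than $\kappa$. We may suppose that $K\le N^\epsilon$, since otherwise trivial bounds suffice. Only $|l|\le2KN$ occur.

Let $S_1$ and $S_2$ be the sums $S$ formed with $(\ba,w_1)$ and $(-\bb,w_2)$. The sum over $hm-kn=l$ is the $l$-th Fourier coefficient of
$$
g(\theta)=S_1(\xi+h\theta)S_2(\xi'-k\theta).
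$$
The heights of $\xi+h\theta$ and $\xi'-k\theta$ are within a factor $K^{O(1)}$ of $\hgt(\theta)$. Put $H_0=N^{1/2-\kappa/2}$. The set where $\hgt(\theta)\le H_0$ is the disjoint union of the arcs $\theta=b/f+\lambda$ with $f\le H_0$ and $|\lambda|\le H_0/(fN)$. On such an arc $\hgt(\theta)=f\max(1,N|\lambda|)$, and we put
$$
g^\sharp(\theta)=S_1^\sharp(\xi+hb/f,h\lambda)\,S_2^\sharp(\xi'-kb/f,-k\lambda).
$$
Elsewhere we put $g^\sharp=0$.

On the part of these arcs where $\hgt(\theta)\asymp H$, all four of the sums $S_i$, $S_i^\sharp$ are $\lle N^{2/3}+N/H$. Lemma \ref{major} then bounds the integral of $|g-g^\sharp|^2$ over this part by $N^{O(\epsilon)}(N^{4/3}H^2+N^2)$. Where $\hgt(\theta)>H_0$ we use Cauchy's inequality and Proposition \ref{minor}. Altogether $\int_0^1|g-g^\sharp|^2\lle N^{7/3-\kappa}$, and hence
$$
\sum_{|l|\le2KN}|\widehat g(l)-\widehat{g^\sharp}(l)|\lle N^{5/3-\kappa/2}.
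$$

In $\widehat{g^\sharp}(l)$, the integral over $\lambda$ may be extended to $\mathbb R$ with a negligible error when $f\le N^{2/5}$. It then equals $J_{ij}(l;W)$. The integral is always $\lle N$. So by \eqref{singterm} the terms with $f>N^{2/5}$ contribute $\lle N^{3/5}$, both to $\widehat{g^\sharp}(l)$ and to $\sum\fS_{ij}J_{ij}$, for each $l\ne0$. Summed over $l$ this is $\lle N^{8/5}$, and the Proposition follows.
\end{proof}

\section{First steps towards Theorem 3}

\noindent We may restrict to $Q/2<q\le Q$. We may also suppose that $T\le Q^\epsilon$ and that $A$ is $(\epsilon,T)$-admissible, since for $T>Q^\epsilon$ trivial bounds suffice. In \S\S6--8 the symbol $\lle$ suppresses factors $Q^{O(\epsilon)}$.

Put $H(s)=e^{s^2}\prod_{i,j}(1-4s^2/(\alpha_i-\beta_j)^2)$. Cauchy's theorem and \eqref{FE} give the approximate functional equation
$$
\cL(\chi;A_{0,t})=\frac1{2\pi i}\int_{(1)}\Big(\cL(\chi;A_{s,t})+\Big(\frac q\pi\Big)^{-2\delta(A)}\frac{G_\fa((A^*)_{s,t})}{G_\fa(A_{-s,t})}\cL(\chi;(A^*)_{s,t})\Big)\Big(\frac q\pi\Big)^{3s}H(s)\frac{ds}s.
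$$
We multiply by $\varphi(t)r^{-it}$ and integrate. Apart from the factor $q^{-2\delta(A)}$, each of the two terms takes the form $\mathcal I_1[r^{-it}\cL(\chi;A_{s,t})]$, for $A$ or for $A^*$, where
$$
\mathcal I_c[g]=\int_{-\infty}^\infty\frac1{2\pi i}\int_{(c)}\Phi(s,t)q^{3s}g(s,t)\frac{ds}s\,dt.
$$
The function $\Phi$ is independent of $q$ and holomorphic for $\Re s\ge-1/8$, $|\Im t|\le1/4$. It is divisible by $\prod_{i,j}(2s+\alpha_i-\beta_j)$. For $\Re s$ bounded, Stirling's formula gives
$$
\Phi(s,t)\lle T^{6\Re s}e^{-|\Im s|-|t|/(2T)}.
$$
Let $\sum'$ denote a sum over the identity and the nine $1$-swaps, and put
$$
\mathcal N(q)=\sumprime_\varpi\cB(q,r;\varpi A)\int_{-\infty}^\infty\Phi(0,t)\cX_\varpi(q;A_{0,t})\,dt.
$$
It suffices to prove, for an absolute $c>0$ independent of $\epsilon$, that
\begin{equation}\label{goal}
\sum_q\bigg|\sumstar_{\chi(-1)=(-1)^\fa}\chi(r)\mathcal I_1[r^{-it}\cL(\chi;A_{s,t})]-\frac{\phi^*(q)}2\mathcal N(q)\bigg|\lle Q^{2-c}.
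\end{equation}
Indeed, \eqref{goal} for $A$ gives ten of the twenty terms in Theorem \ref{thm3}, and \eqref{goal} for $A^*$ gives the other ten.

Let $U$ be a small power of $Q$. Multiply the Fourier transform of $\Phi(s,\cdot)$, taken with the kernel $e^{-it\xi}$, by a smooth cut-off which is $1$ for $|\xi|\le\log U$ and $0$ for $|\xi|\ge\log2U$. Since $\Phi$ is holomorphic for $|\Im t|\le1/4$, this changes $\Phi$ by $\lle U^{-1/4}e^{-|\Im s|}(1+|t|)^{-3}$ when $t$ is real and $|\Re s|\le\epsilon$. By Lemma \ref{sixth}, applied on the line $\Re s=\epsilon$, the left side of \eqref{goal} changes by
\begin{equation}\label{Uerror}
\lle Q^2U^{-1/4}.
\end{equation}
From now on $\Phi$ is the modified function. It keeps its holomorphy and its zeros in $s$. For real $t$ it obeys the same bound, with any negative power of $1+|t|/T$ in place of $e^{-|t|/(2T)}$.

The weight
$$
W_q(x,y)=(xy)^{-1/2}\,\mathcal I_1\big[(xy)^{-s}(rx/y)^{-it}\big]
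$$
is now supported where $|\log(rx/y)|\le\log2U$. It is $\lle(xy)^{-1/2}(Q^3T^6/xy)^B$ for each fixed $B\ge\epsilon$, and each of the derivatives $x\partial_x$, $y\partial_y$, $q\partial_q$ costs $O(T)$.

For every character $\chi\bmod q$, primitive or not, put
$$
F^\pm_\chi(x,y)=\frac1q\tau(\overline\chi,hx)\overline{\tau(\overline\chi,\pm ky)},\qquad B^\pm_\chi=\sum_{m,n}\sigma(m;\ba)\sigma(n;-\bb)F^\pm_\chi(m,n)W_q(m,n).
$$
If $\chi$ is primitive then $F_\chi^\pm=\chi(hx)\overline\chi(\pm ky)$. So the sum over $\chi$ in \eqref{goal} is $\frac12\sum_\pm(\pm1)^\fa\sum^*_\chi B^\pm_\chi$. We use the notation of \S5 with $\pm k$ in place of $k$, and decompose
$$
B^\pm_\chi=\cD^\pm_\chi+\cM^\pm_\chi+\cE^\pm_\chi.
$$
Here $\cD_\chi^\pm$ consists of the terms with $hm=\pm kn$, so that $\cD^-_\chi=0$, and
$$
\cM^\pm_\chi=\sum_{i,j}\sum_{l\ne0}\fS_{ij}(l;F^\pm_\chi)J_{ij}(l;W_q),\qquad\cE^\pm_\chi=\sum_{l\ne0}\cE(l;F^\pm_\chi,W_q).
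$$

\section{Identifying the main terms}

\noindent We shall use the beta integral
\begin{equation}\label{beta}
\int_{\mathbb R^*}\sgn(x)^\fa|x|^u\Big(\frac{|1-x|}{|x|^{1/2}}\Big)^{z-1}\frac{dx}{|x|}=\pi^{1/2}\frac{\Gamma(\frac z2)}{\Gamma(\frac{1-z}2)}\prod_\pm\frac{\Gamma(\frac{1-z}4+\frac{\fa\pm u}2)}{\Gamma(\frac{1+z}4+\frac{\fa\pm u}2)},
\end{equation}
valid for $0<\Re z<1-2|\Re u|$. It follows from Euler's integral on the three intervals cut out by $0$ and $1$; compare \cite[Lemma 8.2]{Y1} and \cite[\S7]{CIS}.

\begin{lemma}\label{mainterms}
If $\chi$ is primitive, then
$$
\sum_\pm(\pm1)^\fa(\cD^\pm_\chi+\cM^\pm_\chi)=\mathcal N(q)+O(Q^{-1/8+O(\epsilon)}).
$$
For any $\chi$, the quantities $\cD^\pm_\chi$ and $\cM^\pm_\chi$ are $\lle1$ if $\chi$ is non-principal, and $\lle Q^{1/2}$ if $\chi$ is principal.
\end{lemma}

\begin{proof}
The bound for $\cD_\chi^+$ follows from \eqref{gauss}. For primitive $\chi$ we have $\cD_\chi^+=\mathcal I_1[\cB(q,r;A_s)]$. We move to $\Re s=-1/8$, the poles of $\cZ(A_s)$ being cancelled by the zeros of $\Phi$. The residue at $s=0$ is the term of $\mathcal N(q)$ belonging to the identity, and the new integral is $\lle Q^{-3/8}$.

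Now fix $i,j$, and let $\varpi$ exchange $\alpha_i$ and $\beta_j$. The function $F_\chi^\pm$ factors over the primes, and is unchanged when $x$ and $y$ are multiplied by the same unit. So $\fS_p(l)$ in \eqref{singprod} depends only on $v_p(l)$. By Mellin inversion, the part of $\cM_\chi^\pm$ belonging to $i,j$ is
\begin{equation}\label{Mint}
\frac1{2\pi i}\int_{(2)}Y^\pm_\infty(z)\,c_ic_j'\prod_pY_p(z)\,dz,
\end{equation}
where
\begin{align*}
Y^\pm_\infty(z)&=\iint W_q(x,y)x^{-\alpha_i}y^{\beta_j}|hx\mp ky|^{z-1}dx\,dy,\\
Y_p(z)&=\sum_{v\ge0}\frac{\fS_p(p^v)}{p^{vz}}=\zeta_p(1)\iint F_p(x,y)|hx\mp ky|_p^{z-1}d\nu_{i,p}(x)\,d\nu'_{j,p}(y).
\end{align*}
For $p\nmid hkq$, \eqref{sing} gives $Y_p(z)/\zeta_p(z)=1+O(p^{4\epsilon-1-\Re z}+p^{4\epsilon-2})$. So $\prod_pY_p(z)$ is $\zeta(z)$ times a product which converges absolutely for $\Re z\ge5\epsilon$.

Put $s=(z-\alpha_i+\beta_j)/2$ and $\mu=-(\alpha_i+\beta_j)/2$. Taking $xy$ and $\lambda=rx/y$ as variables, we find
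\begin{equation}\label{Yinf}
Y_\infty^\pm(z)=\frac{(hk)^{(z-1)/2}r^{-\mu}q^{3s}}{2s}\int_0^\infty\Big(\int_{-\infty}^\infty\Phi(s,t)\lambda^{-it}dt\Big)\lambda^\mu\Big(\frac{|1\mp\lambda|}{\lambda^{1/2}}\Big)^{z-1}\frac{d\lambda}\lambda.
\end{equation}
We move \eqref{Mint} to $\Re z=5\epsilon$. If $\chi$ is non-principal then some $Y_p(1)$ vanishes, and there is no pole at $z=1$. If $\chi$ is principal, the residue is
$$
q^{-1}\phi(q)^2\rho_i(1/q)\rho_j'(1/q)Y_\infty^\pm(1)\lle Q^{1/2}.
$$

We next compute $Y_p$ on the new line, starting with $p\nmid q$. The mean of $|x-y|_p^{z-1}$ over $v_p(x)=m$, $v_p(y)=n$ is $p^{(1-z)\min(m,n)}$ when $m\ne n$. When $m=n$ it is this quantity multiplied by $1-\frac1{p-1}+\frac1{p^z-1}$. In both cases it equals $p^{(1-z)(m+n)/2}\langle X^{m-n}\Theta(X)\rangle$, where
$$
\Theta(X)=\frac{\zeta_p(1)\zeta_p(z)}{\zeta_p(1-z)}\prod_\pm\frac{1-p^{-(1+z)/2}X^{\pm1}}{1-p^{-(1-z)/2}X^{\pm1}}.
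$$
The set $v_p(x)=m$ has $\nu_{i,p}$-measure $\zeta_p(1)^{-1}c_{i,p}^{-1}\sigma(p^m;\ba)p^{m(\alpha_i-1)}$, and there is a similar formula for $\nu_{j,p}'$. We replace $X$ by $p^\mu X$ and sum over $m$ and $n$, which produces $\cL_p(X;A_s)$. The numerator of $\Theta$ cancels the two factors containing $\alpha_i+s$ and $\beta_j-s$, and its denominator supplies the same factors with these shifts exchanged. Thus
\begin{equation}\label{Yp}
Y_p(z)=p^{\frac{1-z}2v_p(hk)+\mu v_p(r)}\frac{\zeta_p(z)}{\zeta_p(1-z)c_{i,p}c'_{j,p}}\big\langle X^{v_p(r)}\cL_p(X;\varpi A_s)\big\rangle.
\end{equation}

Now let $p^c\,\|\,q$. The densities of $\nu_{i,p}$ and $\nu_{j,p}'$ are $\ll|x|_p^{-O(\epsilon)}$. So Cauchy's inequality and \eqref{gauss} give $\fS_p(l)\ll p^{O(c\epsilon)}$, and hence $Y_p(z)\ll p^{O(c\epsilon)}$. Together with \eqref{Yinf} and \eqref{Yp}, this shows that the integral over $\Re z=5\epsilon$ is $\lle1$. The bounds for $\cM_\chi^\pm$ follow.

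If $\chi$ is primitive, then $c_{i,p}c'_{j,p}\fS_p(l)=p^{-c}\sum_{y\bmod p^c}\chi_p(y+l)\overline{\chi_p}(y)$, where $\chi_p$ is the component of $\chi$ at $p$. The sum over $y$ is the Ramanujan sum modulo $p^c$, and so
$$
Y_p(z)=p^{-cz}\frac{\zeta_p(z)}{\zeta_p(1-z)c_{i,p}c'_{j,p}}.
$$
Since $\cZ(\varpi A_s)=\zeta(1-z)c_ic_j'\prod_{i'\ne i,\,j'\ne j}\zeta(1+2s+\alpha_{i'}-\beta_{j'})$, we obtain
$$
c_ic_j'\prod_pY_p(z)=(hk)^{(1-z)/2}r^\mu q^{-z}\frac{\zeta(z)}{\zeta(1-z)}\cB(q,r;\varpi A_s).
$$
We sum \eqref{Yinf} over the signs, using \eqref{beta} with $u=\mu-it$. By the functional equation of $\zeta$, the right side of \eqref{beta} multiplied by $q^{-z}\zeta(z)/\zeta(1-z)$ is exactly $\cX_\varpi(q;A_{s,t})$. As $dz=2\,ds$, the pair $i,j$ contributes
$$
\mathcal I_{3\epsilon}\big[\cX_\varpi(q;A_{s,t})\cB(q,r;\varpi A_s)\big].
$$
We move to $\Re s=-1/8$, where $q^{3s}\cX_\varpi$ has size $q^{-1/8+O(\epsilon)}$ in $q$. The poles of $\cZ$ are again cancelled by the zeros of $\Phi$, and the residue at $s=0$ is the term of $\mathcal N(q)$ belonging to $\varpi$.
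\end{proof}

\section{Completion of the proofs of Theorems 3 and 1}

\noindent By Lemma \ref{mainterms} it remains to bound $\sum_q|\sum^*_\chi\cE_\chi^\pm|$. With $q^*$ the conductor of $\chi$,
$$
\sumstar_{\chi\bmod q}\cE^\pm_\chi=\sum_{d\mid q}\mu(d)\sum_{\substack{\chi\bmod q\\q^*\mid q/d}}\cE^\pm_\chi.
$$

For $d>U$ we bound $B_\chi^\pm$, $\cD_\chi^\pm$ and $\cM_\chi^\pm$ separately. We have
$$
|B_\chi^\pm|=q^{-1}\big|\mathcal I_1\big[r^{-it}D(\tfrac12+s+it,\chi;\ba)D(\tfrac12+s-it,\overline\chi;-\bb)\big]\big|.
$$
For the principal character we move to $\Re s=\frac12+2\epsilon$ and get $B_\chi^\pm\lle Q^{1/2}$. For the others we move to $\Re s=\epsilon$ and use \eqref{Dbound}. A primitive character of conductor $q^*\le Q/U$ occurs $\lle Q/q^*$ times. So by Lemmas \ref{sixth} and \ref{mainterms}, the terms with $d>U$ contribute
\begin{equation}\label{larged}
\lle Q^2/U+Q^{3/2}.
\end{equation}

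For $d\le U$ we open the Gauss sums and use orthogonality, obtaining
$$
\sum_{q^*\mid q/d}F^\pm_\chi(x,y)=\frac{\phi(q/d)}q\sum_{j\bmod d}e\Big(\mp\frac{jky}d\Big)C_j(hx\mp ky),
$$
where $C_j(l)$ is the sum of $e(bl/q)$ over the $b\bmod q$ with $(b(b+jq/d),q)=1$. For $(b,q)=1$, the condition $(b+jq/d,q)=1$ depends only on $b\bmod d$. Hence $|C_j(l)|\le d^2(l,q)$ by \eqref{raman}. Also $\sum_{q\le Q}(l,q)\ll Q|l|^\epsilon$. The terms with $d\le U$ therefore contribute
$$
\ll QU^4\max_F\sum_{l\ne0}|l|^\epsilon\max_q|\cE(l;F,W_q)|,
$$
where $F$ runs over the additive characters of period at most $U$.

We remove the maximum over $q$ by writing $W_q=W_Q-\int_q^Q\partial_uW_u\,du$. We then divide $x$ and $y$ smoothly into dyadic ranges. Since $l\ne0$, only boxes with $\max(x,y)\gg1/T$ occur. Take $N\asymp\max(2,x,y)$. The boxes with $N>Q^{3/2+O(\epsilon)}U$ are negligible. On the others the weight is $\lle U/N$, and Proposition \ref{additive} applies with $K\lle U$. The total is
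$$
\lle U^{O(1)}Q\,(Q^{3/2})^{2/3-\eta_0}\le U^{O(1)}Q^{2-\eta_0}.
$$
Take $U$ to be a sufficiently small fixed power of $Q$. Together with \eqref{Uerror} and \eqref{larged}, this gives \eqref{goal}. Choosing $\epsilon$ small, and $\eta_1\le\epsilon$, we obtain Theorem \ref{thm3}.

To deduce Theorem \ref{thm1}, let $\epsilon=\eta_1/10$ and suppose first that
\begin{equation}\label{torus}
|\alpha_j|=j\epsilon/6\qquad(1\le j\le6).
\end{equation}
Apply Theorem \ref{thm3} with $\fa=0$, $r=1$, $T=6/\epsilon$, and $\varphi(t)$ a constant multiple of $G_0(A_{0,t})$. Since $\phi^\flat(q)=\frac12\phi^*(q)+O(1)$ and $|\delta(A)|\le2\epsilon$, we get $\sum_{q\le Q}|E(q;A)|\ll Q^{2-\eta_1/2}$. Each $E(q;A)$ is holomorphic in $A$. So by the maximum principle the same bound holds throughout the polydisc $|\alpha_j|\le j\epsilon/6$. This proves Theorem \ref{thm1}.

\section{A double Dirichlet series: switching to the complementary divisor}

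\noindent We turn to Theorem \ref{thm2}. Fix $w_0>0$ small in terms of $\eta_1$ and $C_1$. Let $\epsilon$ be much smaller than $w_0$, and assume \eqref{torus}. Our aim is to continue
$$
Z(\omega)=\sum_{q>1}q^{-\omega}\sumflat_{\chi\bmod q}\int_{-\infty}^\infty\Lambda(\chi;A_{0,t})\,dt
$$
to the left of $\Re\omega=3/2$. We introduce a second variable $s$, and put
$$
w=\omega-\delta(A_s)=\omega-3s-\delta(A),\qquad s'=s+\frac{w-1}2.
$$
In inequalities, and in the exponents of upper bounds, the letters $s,s',w,\omega$ will stand for their real parts. In estimates at a prime $p$ we suppress factors $p^{O(\epsilon)}$.

Define
$$
R_p(A)=\frac{\cL_p(X;A)^{-1}}{p^{\omega-\delta(A)}-1},\qquad\cP_p=1+R_p(A_s)+R_p((A_s)^*)-R_p(A)-R_p(A^*).
$$
Given $\chi\bmod q$ and $t$, we evaluate $\cP_p$ at $X=\chi(p)p^{-it}$ if $p\nmid q$, and replace each $\cL_p$ by $1$ if $p\mid q$. For $|\Re s|\le3$ and $\omega\ge20$ put
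$$
Z(s,\omega;A)=\sum_{q>1}q^{-\omega}\sumflat_{\chi\bmod q}\int_{-\infty}^\infty\Lambda(\chi;A_{s,t})\prod_p\cP_p\,dt.
$$
The term $R_p(A_s)$ has the effect of restoring the imprimitive characters. The other terms are included so that
\begin{equation}\label{Zsym}
Z(s,\omega;A)=Z(-s,\omega;A^*),\qquad Z(0,\omega;A)=Z(\omega).
\end{equation}

We now write $Z(s,\omega;A)$ as a sum over the rationals. Put $y=p^{-w}$, $z=p^{1-w}$ and $y'=p^{w-2}$. Write $\cP_p=1+R_p(A_s)+U(X)$, and let $U^\circ$ be the value of $U$ for $p\mid q$. For $s\ge-\epsilon$ and $\omega\ge1$,
\begin{equation}\label{Ubound}
U(X)=\sum_{|j|\le3}O(p^{-\omega-|j|/2})X^j,\qquad U^\circ\ll p^{-\omega}.
\end{equation}
Define $m(n)$ by the expansion $\cL_p(X;A_s)(1+U(X))=\sum_{n\in\mathbb Z}m(n)X^n$ on $|X|=1$. Let $\Delta_q(x)=\sum^*_{\chi\bmod q}\chi(x)$, interpreted as $0$ unless $x$ is coprime to $q$. If $v_p(x)=0$ and $v_p(1-x)=n$, then orthogonality gives
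\begin{equation}\label{ram}
\sum_{c\ge1}y^c\Delta_{p^c}(x)=-y+(1-y)\Big(1-\frac1p\Big)\sum_{j=1}^n(py)^j.
\end{equation}

Take $\Re s=2$. Let $\mathcal T$ be the missing term $q=1$ of $Z(s,\omega;A)$. Expanding the Euler products and using \eqref{ram}, we find
\begin{equation}\label{rational}
Z(s,\omega;A)+\mathcal T=\sum_{x\in\mathbb Q^*}f_\infty(x)\prod_pf_p(x)=\cD+\cG,
\end{equation}
where $\cD$ is the term $x=1$ and $\cG$ is the sum of the others. Here
$$
f_\infty(x)=\frac{\pi^{-\delta(A_s)}}2\int_{-\infty}^\infty G_0(A_{s,t})|x|^{-it}dt,
$$
and
$$
f_p(x)=\begin{cases}m(v_p(x))&\text{if }v_p(x)\ne0,\\C_p+K_p\sum_{j=1}^nz^j&\text{if }v_p(x)=0,\ v_p(1-x)=n,\end{cases}
$$
with $C_p=m(0)-yU^\circ$ and $K_p=(1-1/p)(1+(1-y)U^\circ)$. For $\Re s=2$ and $w\ge w_0/2$, the term of $\cG$ with $x=a/b$ in lowest terms is $\ll|ab|^{-5/2+O(\epsilon)}|a-b|$. So $\cG$ converges absolutely in this whole range.

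For each place $v$ and each $x\ne0,1$ put
$$
f_v'(x)=f_v(x)\Big(\frac{|1-x|_v}{|x|_v^{1/2}}\Big)^{1-w}.
$$
(Primes will never denote derivatives.) By the product formula, $\cG$ is unchanged when every $f_v$ is replaced by $f_v'$. This is the switch to the complementary divisor. If $v_p(x)=n\ne0$ then $f_p'(x)=m(n)z^{|n|/2}$. If $v_p(x)=0$ and $v_p(1-x)=n$, then
$$
f'_p(x)=C_p+K_p'\sum_{j=1}^nz^{-j},\qquad K_p'=(1-z)C_p+zK_p.
$$
Since $py'=1/z$, we may read \eqref{ram} backwards with $y'$ in place of $y$. This gives
$$
f_p'(x)=g(v_p(x))+\kappa_p\sum_{c\ge1}y'^c\Delta_{p^c}(x),\qquad\kappa_p=\frac{K_p'}{(1-y')(1-1/p)},
$$
where $g(0)=C_p+\kappa_py'$ and $g(n)=m(n)z^{|n|/2}$ for $n\ne0$. Define $\cP_p'$ by
$$
\sum_ng(n)X^n=\cL_p(X;A_{s'})\cP'_p(X),
$$
and put $e_p=\sum_{i,j}p^{-1-2s-\alpha_i+\beta_j}$.

\begin{lemma}\label{local}
For $s\ge-\epsilon$, $w\ge w_0/2$ and $\omega\ge7/5$ we have
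$$
m(0)=1+e_p+O(p^{-7/5}),\qquad K_p'=1+O(p^{-w}+p^{-1-2s}+p^{-\omega}).
$$
If also $w\le8/5$ and $s'>0$, then $\cP'_p=\sum_{|j|\le3}b_jX^j$, where
\begin{align*}
b_0&=m(0)+\kappa_py'+O(p^{-1-2s'}+p^{-\omega}),\\
b_j&\ll(p^{-1}+p^{w-2})p^{-|j|(1/2+s')}+p^{-\omega-|j|w/2}\qquad(j\ne0).
\end{align*}
\end{lemma}

\begin{proof}
The first two estimates follow from \eqref{Ubound} and the identity $K_p'=C_p+z(K_p-C_p)$.

Write $\cL_p(X;A_s)^{-1}=F_+F_-$, where $F_\pm$ is the product of the three factors containing $X^{\pm1}$. Put $N_\pm=F_\pm\sum_{\pm n\ge0}m(n)X^n$. For $n>3$ the coefficient of $X^n$ in $N_+$ agrees with that in $(1+U)/F_-$, which is zero. The same argument applies to $N_-$. Using \eqref{Ubound} for the remaining coefficients, we get
$$
N_\pm=m(0)+\sum_{j=1}^3O\big(p^{-(j+2)(1/2+s)}+p^{-\omega-j/2}\big)X^{\pm j}.
$$
Let $F'_\pm$ and $N'_\pm$ be obtained by multiplying each coefficient of $X^n$ by $z^{|n|/2}$. Then $F_+'F_-'=\cL_p(X;A_{s'})^{-1}$, and
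\begin{multline}\label{Pprime}
\cP_p'=m(0)\big(1-(F'_+-1)(F'_--1)\big)+(\kappa_py'-yU^\circ)F'_+F'_-\\
+(N'_+-m(0))F'_-+(N'_--m(0))F'_+.
\end{multline}
The coefficient of $X^{\pm j}$ in $F'_\pm$ is $\ll p^{-j(1/2+s')}\ll p^{-jw/2}$. The estimates for $b_j$ follow.
\end{proof}

At the infinite place we put
$$
\varphi_\fa(t)=\frac1{2\pi}\int_{\mathbb R^*}f'_\infty(x)\sgn(x)^\fa|x|^{it}\frac{dx}{|x|}.
$$
Shifting the contour in the definition of $f_\infty$ gives $(x\partial_x)^jf_\infty(x)\ll\min(|x|,1/|x|)^{1/2+s-2\epsilon}$. Hence, for $w_0/2\le w\le8/5$, the function $\varphi_\fa$ is holomorphic in $|\Im t|\le\frac12+s'-3\epsilon$, and there
\begin{equation}\label{phibound}
\varphi_\fa(t)\ll(1+|\Im w|)^2(1+|t|)^{w-2}.
\end{equation}
To see this, estimate trivially where $|1-x|\ll1/(1+|t|)$, and integrate twice by parts elsewhere. For $w<1$, Mellin inversion gives
\begin{equation}\label{vanish}
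\frac12\sum_\fa\int_{-\infty}^\infty\varphi_\fa(t)\,dt=f_\infty'(1)=0.
\end{equation}

Now let $\Re s=2$ and $w_0/2\le w\le4/5$. We multiply out $\prod_pf_p'(x)$. Since $|\Delta_\ell(a/b)|\le(\ell,a-b)$, the resulting sum over $\ell$ and $x\ne1$ converges absolutely. For each $\ell$ we may restore the term $x=1$, which vanishes by \eqref{vanish}. With $\kappa(\ell)=\prod_{p\mid\ell}\kappa_p$ we obtain $\cG=\sum_{\ell\ge1}\cG_\ell$, where
\begin{equation}\label{dual}
\cG_\ell=\kappa(\ell)\ell^{w-2}\sumstar_{\psi\bmod\ell}\int_{-\infty}^\infty\varphi_\fa(t)\cL(\psi;A_{s',t})\prod_{p\nmid\ell}\cP'_p(\psi(p)p^{-it})\,dt
\end{equation}
and $\psi(-1)=(-1)^\fa$. This is again a sixth moment, and we shall apply Theorem \ref{thm3} to it.

\section{Analytic continuation}

\noindent Put $\nu_\varpi=\delta(A_{s'})-\delta(\varpi A_{s'})$, which is $2js'+O(\epsilon)$ for a $j$-swap. For the $1$-swaps we have $\nu_\varpi-w=2s+\alpha_i-\beta_j-1$. For the $3$-swap, which we denote by $*$,
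\begin{equation}\label{pole}
\nu_*-w=2\omega-3.
\end{equation}
Let $\Pi(s,\omega)$ be the product of the linear forms
$$
w-2,\qquad2s'+\alpha_i-\beta_j-1\quad(i,j\le3),\qquad\nu_\varpi-w\quad(\varpi\text{ a $1$-swap or $2$-swap}),
$$
and of the same forms with $(s,A)$ replaced by $(-s,A^*)$. The zeros of $\Pi(0,\omega)$ all lie within $O(\epsilon)$ of $2$. By \eqref{Zsym} and Cauchy's theorem, for any $V>0$ and $\omega\ge20$,
\begin{equation}\label{cauchy}
\Pi(0,\omega)Z(\omega)=\frac1{2\pi i}\int_{(2)}\Big(\Pi(s,\omega)Z(s,\omega;A)V^s+\Pi(-s,\omega)Z(s,\omega;A^*)V^{-s}\Big)e^{s^2}\frac{ds}s.
\end{equation}
Call a function \emph{tame} if it is holomorphic and grows at most polynomially in the imaginary parts of its variables.

\begin{proposition}\label{cont}
The function $(\omega-\frac32)\Pi(0,\omega)Z(\omega)$ is tame for $\omega\ge\frac32-\frac{w_0}5$.
\end{proposition}

\begin{proof}
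By symmetry it is enough to treat the first term in \eqref{cauchy}, into which we insert \eqref{rational}. Consider a path in the $(\Re s,\Re\omega)$-plane along which $s>0$ and $\omega$ does not increase. If an integrand is tame over a neighbourhood of this path, then its integral continues tamely in $\omega$, because we may move the line of integration as we follow the path. We use different paths for different terms. All the estimates below hold in neighbourhoods of the paths described.

\smallskip
\emph{The terms $\cD$ and $\mathcal T$.} We first decrease $\Re s$ to $1/10$, and then decrease $\Re\omega$ to $1.45$. Throughout, $w\ge1.1$. We have
$$
\cD=f_\infty(1)\,\zeta(w-1)\prod_pK_p',
$$
and so $(w-2)\cD$ is tame by Lemma \ref{local}. Next,
$$
\mathcal T=\pi^{-\delta(A_s)}\int_{-\infty}^\infty G_0(A_{s,t})\prod_{j=1}^3\zeta(\tfrac12+s+\alpha_j+it)\zeta(\tfrac12+s-\beta_j-it)\prod_p\cP_p(p^{-it})\,dt.
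$$
The factors other than the zeta-functions are holomorphic for $|\Im t|\le1/2$, by \eqref{Ubound}. As $\Re s$ passes $1/2$ we indent the contour. Afterwards the continuation is given by the same integral together with the residues at $it=\frac12-s-\alpha_i$ and $it=s-\frac12-\beta_j$. Its only poles are at $2s+\alpha_i-\beta_j=1$, so $\Pi\mathcal T$ is tame.

\smallskip
For $\cG$ we keep $\Re s=2$, decrease $\Re w$ to $3/4$, and then use \eqref{dual}.

\smallskip
\emph{The term $\cG_1$.} We keep $\Re w=3/4$ and decrease $\Re s$ to $6/25$. At the end $\Re\omega=1.47+O(\epsilon)$, and throughout $s'>1/9$. By Lemma \ref{local}, $\prod_p\cP_p'(p^{-it})$ converges absolutely for $|\Im t|\le\max(\frac12-s',0)+\frac1{100}$. The function $\varphi_0$ is holomorphic in the same strip. The integral over $t$ converges by \eqref{phibound} and the bound $\int_1^T|\zeta(\sigma+it)|^6dt\ll T^{1+\epsilon}$ for $\sigma\ge7/12$ (see \cite[Theorem 8.4]{Iv}). We continue $\cG_1$ in the same way as $\mathcal T$. Its only poles are at $2s'+\alpha_i-\beta_j=1$, so $\Pi\cG_1$ is tame.

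\smallskip
\emph{The terms with $\ell>1$.} We decrease $\Re w$ to $w_0$, still with $\Re s=2$. We then keep $\Re w=w_0$ and decrease $\Re s'$ to $w_0/12$. At the end $\Re\omega=\frac32-\frac{w_0}4+O(\epsilon)$. In what follows we suppress fixed powers of $2+|\Im s|+|\Im w|$.

Each $\cG_\ell$ with $\ell>1$ is holomorphic along this path. By Lemmas \ref{sixth} and \ref{local} and by \eqref{phibound}, the sum $\sum_{H<\ell\le2H}\cG_\ell$ is $\ll H^{w_0+O(\epsilon)}$ for $s'\ge w_0/12$. Trivially it is $\ll H^{w_0-1+O(\epsilon)}$ when $\Re s=2$. By the Phragm\'en--Lindel\"of principle, the sum over dyadic $H$ converges and is tame for $s'\ge3w_0$.

Now let $w_0/12\le s'\le4w_0$. By Lemma \ref{local} we may expand
$$
\prod_{p\nmid\ell}\cP_p'(\psi(p)p^{-it})=\sum_{\substack{r=h/k\\(hk,\ell)=1}}c_\ell(r)\psi(r)r^{-it},\qquad\sum_r(hk)^{1/10}\sup_\ell|c_\ell(r)|\ll1.
$$
Let $\cM\cG_\ell$ be the result of replacing each twisted moment in \eqref{dual} by its main term from Theorem \ref{thm3}. For $H<\ell\le2H$ take $T=6\epsilon^{-1}(2+|\Im s'|)H^{\eta_1/(2C_1)}$. In both $\cG_\ell$ and $\cM\cG_\ell$ we discard the terms with $hk>T$, and replace $\varphi_\fa(t)$ by $\varphi_\fa(t)e^{-(t/T)^2}$. By Lemma \ref{sixth} and \eqref{phibound}, this costs $H^{w_0+O(\epsilon)}T^{-1/10}$ in total. Theorem \ref{thm3}, with the shifts $A_{s'}$, applies to what remains. Its absolute values allow for the dependence of $\kappa(\ell)c_\ell(r)$ on $\ell$. Thus
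$$
\sum_{H<\ell\le2H}|\cG_\ell-\cM\cG_\ell|\ll H^{w_0+O(\epsilon)}\big(H^{-\eta_1/(20C_1)}+H^{-\eta_1/2}\big).
$$
For small $w_0$, it follows that $\sum_{\ell>1}(\cG_\ell-\cM\cG_\ell)$ is tame.

It remains to continue $\sum_\ell\cM\cG_\ell$. We may include $\ell=1$, as $\cM\cG_1$ is tame. The identity permutation contributes nothing, by \eqref{vanish}. For $3w_0\le s'\le4w_0$ the sums for the other $\varpi$ converge absolutely, and
\begin{equation}\label{dualmain}
\sum_{\ell\ge1}\cM\cG_\ell=\sum_{\varpi\ne1}\cJ_\varpi\,\cZ(\varpi A_{s'})\prod_p\frac{I_{p,\varpi}}{\cZ_p(\varpi A_{s'})},
\end{equation}
where
\begin{align*}
\cJ_\varpi&=\frac12\sum_\fa\int_{-\infty}^\infty\varphi_\fa(t)\cX_\varpi(1;A_{s',t})\,dt,\\
I_{p,\varpi}&=\big\langle\cP_p'(X)\cL_p(X;\varpi A_{s'})\big\rangle+\kappa_p\sum_{c\ge1}\frac{\phi^*(p^c)}{p^{c(2+\nu_\varpi-w)}}.
\end{align*}
For $w_0/12\le s'\le4w_0$ the factors $\cJ_\varpi$ and $\cZ(\varpi A_{s'})$ are tame. By Lemma \ref{local}, the Euler factor in \eqref{dualmain} is $1+p^{-1-\nu_\varpi+w}+O(p^{-1-w_0/10})$. So the product is $\zeta(1+\nu_\varpi-w)$ times an absolutely convergent product. The poles from the $1$-swaps and $2$-swaps are cancelled by $\Pi$. By \eqref{pole}, the pole from the $3$-swap lies at $\omega=3/2$.
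\end{proof}

\section{The secondary term: completion of the proof of Theorem 2}

\noindent Let $\cC(A)$ be the residue of $Z(\omega)$ at $\omega=3/2$. The residue of \eqref{dualmain} there is
$$
\cR(s;A)=\frac12\cJ_*\,\cZ((A_{s'})^*)\prod_p\Big(1-\frac1p\Big)\frac{I_{p,*}}{\cZ_p((A_{s'})^*)},
$$
in which now
\begin{equation}\label{Istar}
I_{p,*}=\big\langle\cP'_p(X)\cL_p(X;(A_{s'})^*)\big\rangle+\kappa_p\Big(\frac1p-\frac1{p^2}-\frac1{p^3}\Big).
\end{equation}
Let $\sigma_1$ be the value of $\Re s$ at which $\Re w=w_0$ when $\omega=3/2$. Taking residues in \eqref{cauchy} gives
\begin{equation}\label{residue}
\Pi(0,\tfrac32)\cC(A)=\frac1{2\pi i}\int_{(\sigma_1)}\Big(\Pi(s,\tfrac32)\cR(s;A)V^s+\Pi(-s,\tfrac32)\cR(s;A^*)V^{-s}\Big)e^{s^2}\frac{ds}s.
\end{equation}

We continue $\cR(s;A)$ to the strip $-\epsilon\le s\le\sigma_1$, where $w_0\le w\le\frac32+O(\epsilon)$ and $s'=\frac w6+O(\epsilon)$. The factor $\cJ_*$ is tame there, by \eqref{phibound} and Stirling's formula. Put $\lambda_j=p^{-1/2+s'-\beta_j}$ and $\mu_j=p^{-1/2+s'+\alpha_j}$. Expanding to the second order, we have
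$$
\frac{\langle\cL_p(X;(A_{s'})^*)\rangle}{\cZ_p((A_{s'})^*)}=1-\Big(\sum_{i<j}\lambda_i\lambda_j\Big)\Big(\sum_{i<j}\mu_i\mu_j\Big)+O(p^{-3+6s'})=1-e_p+O(p^{-3/2}).
$$
The last step uses $\prod_j\lambda_j\mu_j=p^{w-3}$, which holds because $\nu_*=w$. The term $-e_p$ cancels the term $e_p$ in $m(0)$. Also $\langle X^j\cL_p(X;(A_{s'})^*)\rangle\ll p^{-|j|(1/2-s')}$, and $1+\kappa_py'=(1-y')^{-1}+O(p^{-3/2})$. Lemma \ref{local} and \eqref{Istar} therefore give
$$
\Big(1-\frac1p\Big)\frac{I_{p,*}}{\cZ_p((A_{s'})^*)}=\zeta_p(2-w)\big(1+O(p^{-1-w_0/4})\big).
$$
So the only possible pole of $\cR(s;A)$ in the strip is at $w=1$. It is cancelled by the factor $2\omega-w-2$ of $\Pi$, which is the reflection of $w-2$.

In the first term of \eqref{residue} we move to $\Re s=-\epsilon$, and then we let $V\to\infty$. Both integrals tend to $0$, and we are left with $\cC(A)=\cR(0;A)$. Writing $\delta=\delta(A)$, this reads
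\begin{equation}\label{CA}
\cC(A)=\frac12\cJ_*\,\mathcal W\prod_p\Big(1-\frac1p\Big)\frac{I_{p,*}}{\mathcal W_p},\qquad\mathcal W=\zeta(\tfrac12+\delta)\prod_{i,j=1}^3\zeta(\tfrac12+\delta-\alpha_i+\beta_j).
\end{equation}
Here $\mathcal W_p$ is the Euler factor of $\mathcal W$, and $\cJ_*$ and $I_{p,*}$ are evaluated at $s=0$, $\omega=3/2$. The product converges absolutely, and \eqref{CA} is holomorphic in the whole polydisc $|\alpha_j|\le\epsilon$.

We can now finish. The series $\sum_q\phi^*(q)\cB(q,1;\varpi A)q^{\delta(\varpi A)-\omega}$ is $\zeta(\omega-1-\delta(\varpi A))$ times an Euler product which converges absolutely for $\omega\ge5/4$. By Proposition \ref{cont}, it follows that $\sum_{q>1}E(q;A)q^{-\omega}$ continues with polynomial growth to $\omega\ge\frac32-\frac{w_0}5$. Its only possible poles are a simple pole at $3/2$, with residue $\cC(A)$, and poles within $O(\epsilon)$ of $2$. The latter do not occur, since by Theorem \ref{thm1} the series converges absolutely there. Mellin inversion gives Theorem \ref{thm2} for shifts satisfying \eqref{torus}, and the maximum principle extends it to all sufficiently small shifts.

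\medskip
Finally we take $A=0$ and prove Corollary \ref{cor2}. Put $x=p^{-1/2}$, so that $y=x^3$ and $z=y'=x$. Since $\cP_p=1$ at $s=0$, we have
$$
\sum_ng(n)X^n=\sum_n\gamma(n)x^{|n|/2}X^n-x^3+\kappa_px,\qquad\kappa_p=\frac{\gamma(0)-x^3}{1-x^2}+x+x^2+x^3.
$$
Here $\gamma(n)=\gamma(-n)$ are the coefficients of $\cL_p(X;0)$, given by
$$
\sum_{n\ge0}\gamma(n)X^n=\frac{1+4x^2+x^4-3x^3(3+x^2)X+3x^4(1+x^2)X^2}{(1-x^2)^5(1-xX)^3}.
$$
Further $F'_\pm=(1-x^{3/2}X^{\pm1})^3$, and the function $\cL_p$ in \eqref{Istar} is $\prod_\pm(1-x^{1/2}X^{\pm1})^{-3}$. For $j=0,1,2$ the values of $(1-x)^2x^{-j/2}\langle X^jF'_-\cL_p\rangle$ are
$$
1+7x+10x^2+x^3-2x^4+x^5,\qquad3+9x+6x^2,\qquad6+9x+3x^2,
$$
and $\langle F_+'F_-'\cL_p\rangle=1+9x+18x^2+x^3-18x^4-9x^5-x^6$. Substituting in \eqref{Istar} gives $I_{p,*}=I(p^{-1/2})$, where
\begin{equation}\label{Ix}
\begin{aligned}
I(x)={}&(1-x^2)^{-5}\big(1+10x+50x^2+150x^3+285x^4+352x^5\\
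&\qquad\qquad\qquad+285x^6+150x^7+50x^8+10x^9+x^{10}\big)\\
&+x^2+10x^3+19x^4-20x^6-20x^7-21x^8-10x^9-x^{10}.
\end{aligned}
\end{equation}
The sum of the two polynomials here has non-negative coefficients. Hence $I(x)>0$ for $0<x<1$, and the Euler product in Corollary \ref{cor2} is positive.

At the infinite place put $k(x)=|x|^{1/4}|1-x|^{-1/2}$, so that $f_\infty'=f_\infty k$. By \eqref{beta} with $z=1/2$, the function $\cX_*(1;A_{1/4,t})$ is the cube of the Mellin transform of $k$. Parseval's formula on the group $\mathbb R^*$, with measure $dx/|x|$ and convolution $*$, shows that $\cJ_*$ equals
\begin{equation}\label{Jdef}
J=\int_{\mathbb R^*}f_\infty(x)\,k(x)\,(k*k*k)(x)\frac{dx}{|x|},\qquad f_\infty(x)=\frac12\int_{-\infty}^\infty\Big|\Gamma\Big(\frac14+\frac{it}2\Big)\Big|^6|x|^{-it}dt.
\end{equation}
Now $|\Gamma(\frac14+\frac{it}2)|^2$ is the Mellin transform of a positive multiple of $(x+1/x)^{-1/2}$. So $f_\infty$ is a convolution of positive functions, and $J>0$. Since $\zeta(\frac12)\ne0$, the constant $\cC=\cC(0)$ is positive. This proves Corollary \ref{cor2}.

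\end{document}
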